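\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{condition}{Condition}[section]
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\pE}{\tilde{\mathbb{E}}}
\newcommand{\mathn}{\mathcal{N}}
\newcommand{\snr}{\mathsf{SNR}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator*{\ave}{ave}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator{\tr}{tr}

\title{Quasi-Polynomial Time Clustering in Gaussian Mixture Models\\ with an Arbitrary Unknown Covariance Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the computational cost of clustering a Gaussian mixture in $\R^d$ whose components share an unknown covariance matrix of arbitrary condition number. Suppose each cluster holds at least a fraction $w$ of the data. We give a procedure that estimates the covariance matrix within a constant factor in every direction, with no separation assumption. It uses $d^{O(\log(1/w))}$ observations and, up to a polylogarithmic factor in the largest distance between centers, $d^{O(\log(1/w))}$ time. If the centers are at Mahalanobis distance at least $C\sqrt{\log(1/w)}$, the procedure recovers all clusters, and one more step attains the optimal error exponent. This settles the quasi-polynomial clustering problem left open by Buhai and Steurer. Like the adjusted Lloyd's algorithm of Chen and Zhang, the procedure alternates between grouping the data and correcting the metric, but it needs no initialization.
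\end{abstract}

\section{Introduction}

The Gaussian Mixture Model (GMM) is the standard setting in which to ask when clusters can be found efficiently. In its version with a common covariance matrix, one observes
\[
Y_j=\theta_{z_j}+\epsilon_j,\qquad \epsilon_j\overset{ind}{\sim}\mathn(0,\Sigma),\qquad j\in[n].
\]
The labels $z_j\in[k]$, the centers $\theta_a\in\R^d$ and the matrix $\Sigma$ are all unknown. Let $w$ be the smallest cluster proportion and $\snr$ the smallest Mahalanobis distance between two centers. When $w\ge k^{-O(1)}$, the mixture is called well separated if $\snr\ge C\sqrt{\log k}$ for a large constant $C$. Below this order, even an oracle that knows the parameters may mislabel most points.

The case $\Sigma=I_d$ is well understood. Lu and Zhou \cite{LZ} found the optimal error rate, and Regev and Vijayaraghavan \cite{RV} identified $\sqrt{\log k}$ as the threshold for learning from polynomially many samples. Quasi-polynomial algorithms at this separation appear in \cite{DKS18,HL,KSS}. Polynomial time was later reached at a slightly larger separation \cite{LL}, at the optimal separation when all distances are comparable \cite{DK}, and for density estimation \cite{DD}. All of these results need to know the shape of the noise, or measure separation against its largest variance.

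An unknown $\Sigma$ changes the problem, because the clusters may be thin parallel pancakes that no Euclidean distance reveals. General methods \cite{MV,BDHKKK} have a cost exponential in $k$. When exponentially small weights are allowed, statistical query (SQ) algorithms need $d^{\Omega(k)}$ resources \cite{DKS17}. Efficient affine-invariant methods are known for two clusters or under stronger separation \cite{BV,DDW}. Chen and Zhang \cite{CZ} showed that the minimax misclustering rate is $\exp(-(1+o(1))\snr^2/8)$, and that it is attained by a Lloyd iteration that re-estimates $\Sigma$ in each round. Their guarantee assumes $\snr/k\to\infty$, a bounded condition number and a good initialization.

Two papers come closest to our question. Buhai and Steurer \cite{BS} showed that the exponential hardness depends on the small weights. For a well-separated mixture with $w\ge k^{-O(1)}$, they find in quasi-polynomial time a bipartition that separates \emph{one pair} of components. They obtain a full clustering when the centers are colinear, or when the largest separation is also suitably bounded. Anderson, Bafna, Buhai, Kothari and Steurer \cite{ABBKS} obtain a full clustering of separated mixtures from $n=d^{O(\log(1/w))}f(1/w)$ samples in time $n^{O(\log(1/w))}$. Here $f$ does not depend on $d$, but we know of no quasi-polynomial bound on it. In the other direction, testing such a mixture against a single Gaussian has SQ complexity $d^{\Omega(\log k)}$, even for equal weights \cite{DKKLP}. To our knowledge, it has remained open whether \emph{every} well-separated mixture with $w\ge k^{-O(1)}$ can be clustered in quasi-polynomial time.

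In this paper we show that it can. There are two contributions.

The first concerns the covariance matrix. From $n=d^{O(\log(1/w))}$ observations we compute $\hat\Sigma$ with
\[
C^{-1}\hat\Sigma\preceq\Sigma\preceq C\hat\Sigma .
\]
Nothing is assumed about the centers or the condition number. The running time is $n^{O(1)}$ times a polylogarithmic factor in the largest Mahalanobis distance between centers. The result extends to cluster covariances that differ from one another by a constant factor.

The second concerns clustering. If $\snr\ge C\sqrt{\log(1/w)}$, we recover the number of clusters and a classification rule with error $\exp(-\snr^2/C)$ at the same cost. As $\snr/\sqrt{\log(1/w)}\to\infty$ and $n\to\infty$, the error is
\[
\exp\left(-(1+o(1))\frac{\snr^2}{8}\right),
\]
which is optimal. Compared with \cite{BS}, we remove all restrictions on the configuration of the centers. Compared with \cite{ABBKS}, we remove the factor $f$ and lower the exponent of $d$ in the running time from $O(\log^2(1/w))$ to $O(\log(1/w))$. This is the order in the SQ bound of \cite{DKKLP}.

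The idea we take from \cite{CZ} is to alternate between grouping the data in the current metric and using the groups to correct that metric. As there, the analysis is a deterministic one-step argument under conditions that hold for all iterates at once. What is new is the correction step, which makes progress from any metric that is not yet accurate.

\paragraph{Paper Organization.} Section~\ref{sec:cov} presents the covariance estimator, and Section~\ref{sec:clu} the clustering procedure with its lower bounds. Their proofs are in Sections~\ref{sec:pf1} and~\ref{sec:pf2}. Section~\ref{sec:tech} collects the technical lemmas.

\paragraph{Notation.} We write $[n]=\{1,\dots,n\}$ and $\ave_{i\in I}x_i=|I|^{-1}\sum_{i\in I}x_i$. An average with no stated range is over $[n]$ or $[n]^2$. For a symmetric matrix $S$ we put $S(v)=v^TSv$, and $\preceq$ is the positive semidefinite order. The standard normal upper tail is $\bar\Phi$. We use $(t/3)^t\le(2t-1)!!\le t^t$ without comment. The relation $a\lesssim b$ means $a\le Cb$ for a constant $C$ depending only on the parameter $\kappa$ defined below.

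\section{Covariance Estimation without Separation}\label{sec:cov}

\subsection{Model}
We allow the cluster covariances to differ by a known factor $\kappa\ge1$:
\begin{equation}\label{eq:model}
Y_j=\theta_{z_j}+\epsilon_j,\qquad \epsilon_j\overset{ind}{\sim}\mathn(0,\Sigma_{z_j}),\qquad \Sigma\preceq\Sigma_a\preceq\kappa\Sigma\quad\text{for all }a\in[k].
\end{equation}
Here $\Sigma$ is any positive definite matrix. Thus $\kappa$ is not a condition number, and $\kappa=1$ is the model of the introduction.

The labels are fixed. We set $I_a=\{j:z_j=a\}$ and assume
\begin{equation}\label{eq:size}
|I_a|\ge2^{-L}n\quad\text{for all }a\in[k],
\end{equation}
where $L\ge2$ is a known integer. In particular $k\le2^L$. The value of $k$ need not be known. If the labels are i.i.d.\ with smallest probability $w$, then \eqref{eq:size} holds with $L=\lceil\log_2(4/w)\rceil$ except with probability $ke^{-nw/8}$. Finally, let
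\[
\Delta_{a,b}=\norm{\Sigma^{-1/2}(\theta_a-\theta_b)},\qquad \Gamma=\max_{a,b}\Delta_{a,b}.
\]

\subsection{Adaptive Procedure}
The procedure maintains an invertible matrix $W$ and works with $X_j=WY_j$. Its aim is to make $S=W\Sigma W^T$ comparable to the identity. The parameters are
\begin{gather*}
K_0=196\kappa,\qquad K_1=2^{21}\kappa K_0,\qquad K=24K_1,\qquad \eta=(64\kappa K_0)^{-1},\qquad N=\lceil2^{21}KK_0\rceil^2L,\\
r=40\sqrt{KL},\qquad c=128\sqrt{KN},\qquad T_1=(K_1L)^L,\qquad T_2=(2^{12}KN)^N .
\end{gather*}
Only their orders matter: $N\asymp L$, $r\asymp c\asymp\sqrt L$, and the first four are constants.

\paragraph{Testing a Direction.} Let $q_p(v)$ be the $\lceil pn\rceil$-th largest of the numbers $\ip v{X_j}$. Define
\begin{equation}\label{eq:stat}
\hat s(v)=\frac{q_{p_2}(v)-q_{p_1}(v)}{\sqrt{\kappa L}},\qquad p_1=e^{-2L},\quad p_2=e^{-18\kappa L}.
\end{equation}
Both quantiles lie beyond the center that is extreme in direction $v$, so their difference sees only noise. We will show that $\hat s(v)\asymp\sqrt{S(v)}$ for every $v$. The remaining task is to propose directions in which the metric is wrong.

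\paragraph{Pseudo-expectations.} A pseudo-expectation is a linear functional $\pE$ on polynomials in $v\in\R^d$ of degree at most $4N$ such that
\[
\pE1=1,\qquad \pE p^2\ge0\ \ (\deg p\le2N),\qquad \pE[(\norm v^2-1)p]=0\ \ (\deg p\le4N-2).
\]
Evaluation at a unit vector is an example. Every pseudo-expectation satisfies $(\pE p)^2\le\pE p^2$ when $\deg p\le2N$.

Pseudo-expectations form a compact spectrahedron with the uniform measure on the sphere in its relative interior. A linear objective can therefore be optimized over them to additive accuracy $1$ in time polynomial in $(2d)^N$ and the logarithm of its coefficients \cite{GLS}. Below, ``maximize'' and ``minimize'' refer to this accuracy. We count real arithmetic operations and charge $d^{O(1)}$ for an eigendecomposition.

\begin{algo}[$\mathrm{Filter}(\{D_i\}_{i\in J},t,T)$]\label{alg:filter}
Set $\omega_i=1$ for all $i\in J$, and repeat the following.
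\begin{enumerate}
\item Find $\pE$ maximizing $\ave_{i\in J}\omega_i\tau_i$, where $\tau_i=\pE\ip v{D_i}^{2t}$.
\item If the value found is at most $T$, return $\omega$. Otherwise replace each $\omega_i$ by $\omega_i(1-\tau_i/\tau_{\max})$, where $\tau_{\max}=\max\{\tau_i:\omega_i>0\}$.
\end{enumerate}
\end{algo}

\begin{algo}[Metric adjustment]\label{alg:main}
Let $W$ be the inverse square root of the sample covariance matrix of $Y$. Repeat the following round, starting each time with $X_j=WY_j$ and an empty candidate set $\mathcal C$.
\begin{enumerate}
\item \emph{Group the data.} Let $(\omega_{jl})=\mathrm{Filter}(\{X_j-X_l\}_{(j,l)\in[n]^2},L,T_1)$. For each $\pE$ found in this call, each pair $(j,l)$ and each integer $0\le s<L$, add to $\mathcal C$ an orthonormal eigenbasis of
\[
\pE\big[\ip v{X_j-X_l}^{2s}vv^T\big].
\]
\item \emph{Update the centers.} Put $m_j=\sum_l\omega_{jl}X_l/\sum_l\omega_{jl}$, or $m_j=X_j$ if the denominator is zero.
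\item \emph{Search for a thin direction.} For each $j$, let $(\omega'_l)=\mathrm{Filter}(\{X_l-m_j\}_{l\in[n]},N,T_2)$. Find $\pE$ minimizing
\begin{equation}\label{eq:obj}
\ave_l\ \omega'_l\,\pE\big(c+\ip v{X_l-m_j}\big)^{2N},
\end{equation}
and add to $\mathcal C$ an orthonormal eigenbasis of $\pE[vv^T]$.
\item \emph{Update the metric.} If some $e\in\mathcal C$ has $\hat s(e)\ge14\sqrt\kappa$, take that $e$ and $\gamma=2^{-1/2}$. Otherwise, if some $e\in\mathcal C$ has $\hat s(e)\le1/2$, take that $e$ and $\gamma=2^{1/2}$. In either case replace $W$ by $(I_d+(\gamma-1)ee^T)W$. If there is no such $e$, stop and output $W$, $\hat\Sigma=(W^TW)^{-1}$ and $m_1,\dots,m_n$.
\end{enumerate}
\end{algo}

Step 3 is the main new ingredient. Suppose the noise is very thin in a direction $u$ and the centers fill a fine grid along $u$. In the interior of the grid, low-degree moments cannot tell that the noise is thin. At the end of the grid they can, because the data stop abruptly. The shift $c$ makes \eqref{eq:obj} sensitive to one tail only, and trying every $m_j$ ensures that we visit the extreme cluster.

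\begin{theorem}\label{thm:cov}
There is a constant $C$, depending only on $\kappa$, such that the following holds. Assume \eqref{eq:model}, \eqref{eq:size} and $n\ge(2d)^{CL}$. With probability at least $1-n^{-1/2}$, Algorithm~\ref{alg:main} stops after at most $Cd\log(2+\Gamma)$ rounds and $(n\log(2+\Gamma))^{O(1)}$ operations, and
\[
\eta\hat\Sigma\preceq\Sigma\preceq K\hat\Sigma .
\]
Moreover, in each cluster $I_a$, all but a fraction $2^{-L-2}$ of the indices $j$ satisfy $\norm{m_j-W\theta_a}\le r$.
\end{theorem}

Some remarks are in order. The sample size does not depend on $\Gamma$ or $\Sigma$. The running time depends on them only through $\log\Gamma$, which is at most polynomial in the bit length of the parameters. The constants are far too large for practical use, so the theorem should be read as a complexity result. For sharp statistical rates with fixed $k$ and bounded parameters, see \cite{Bui}.

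Several components have precedents. Certified Gaussian moment bounds come from \cite{HL,KSS}, filtering pairwise differences from \cite{DKKPP}, and reweighting a pseudo-expectation by a power of a linear form from \cite{BKS}. The use of moments of order $\log(1/w)$ to detect thin directions is due to \cite{BS}. Reading the noise variance from the tails is familiar in deconvolution \cite{Matias}, and repeated constant-factor preconditioning is used in \cite{KLSU}.

\section{Clustering at the Optimal Separation}\label{sec:clu}

\subsection{Model}
We keep \eqref{eq:model} and \eqref{eq:size}, and now let $k\ge2$.

\paragraph{Signal-to-noise Ratio.} As in \cite{CZ}, we define $\snr=\min_{a\ne b}\Delta_{a,b}$.

\paragraph{Loss Function.} Our procedure outputs a rule $g:\R^d\to[k]$. We measure it by its error on a new observation from the worst cluster:
\[
h(g)=\min_\psi\max_{a\in[k]}\ \p_{Y\sim\mathn(\theta_a,\Sigma_a)}\big(\psi(g(Y))\ne a\big),
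\]
where $\psi$ ranges over permutations of $[k]$. We also bound the error on the sample itself.

\subsection{Lower Bound}
The following standard facts give the benchmarks. Part (i) is the testing bound behind the minimax rate in \cite{CZ}.

\begin{lemma}\label{lem:lower}
Let $\kappa=1$.
(i) Every rule $g$ satisfies $h(g)\ge\bar\Phi(\snr/2)$.
(ii) If $d\ge k$, then for every value of $\snr$ there are parameters for which every rule satisfies $h(g)\ge1-(\snr^2/2+\log2)/\log k$.
\end{lemma}

Hence the exponent $\snr^2/8$ cannot be improved, and separation of order $\sqrt{\log k}$ is necessary in general.

\subsection{Rate-Optimal Adaptive Procedure}

\begin{algo}[Clustering]\label{alg:clu}
Run Algorithm~\ref{alg:main}, and then do the following.
\begin{enumerate}
\item Call $m_j$ \emph{popular} if $\norm{m_l-m_j}\le2r$ for at least $2^{-L-1}n$ indices $l$. Choose a maximal family $\{\hat m_a\}$ of popular points with pairwise distances greater than $6r$. Let $g_0(y)=\argmin_a\norm{Wy-\hat m_a}$.
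\item With $\hat z_j=g_0(Y_j)$, compute
\[
\hat\theta_a=\ave_{j:\hat z_j=a}Y_j,\qquad \tilde\Sigma=\ave_j\,(Y_j-\hat\theta_{\hat z_j})(Y_j-\hat\theta_{\hat z_j})^T .
\]
Let $g_1(y)=\argmin_a(y-\hat\theta_a)^T\tilde\Sigma^{-1}(y-\hat\theta_a)$.
\end{enumerate}
\end{algo}

Step 2 is one iteration of the adjusted Lloyd's algorithm of \cite{CZ}.

\begin{theorem}\label{thm:clu}
There are constants $C,C'$, depending only on $\kappa$, such that the following holds. Assume \eqref{eq:model}, \eqref{eq:size}, $n\ge(2d)^{CL}$ and $\snr\ge C\sqrt L$. With probability at least $1-n^{-1/2}$, Algorithm~\ref{alg:clu} uses $(n\log(2+\Gamma))^{O(1)}$ operations, finds exactly $k$ clusters, and satisfies
\begin{equation}\label{eq:g0}
h(g_0)\le\exp(-\snr^2/C').
\end{equation}
If $\kappa=1$, then also
\begin{equation}\label{eq:g1}
h(g_1)\le\exp\left(-\Big(1-C'\Big(\frac{\sqrt L}{\snr}+n^{-1/8}\Big)\Big)\frac{\snr^2}{8}\right).
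\end{equation}
For either rule, the fraction of each $I_a$ that is mislabeled exceeds the stated bound by at most $n^{-1/5}$.
\end{theorem}

Taking $L=O(\log k)$ answers the question raised in the introduction.

\begin{corollary}
Let $d,k\ge2$. Consider a mixture of $k$ Gaussians in $\R^d$ with an arbitrary unknown common covariance matrix and weights at least $k^{-A}$. If $\snr\ge C_A\sqrt{\log k}$, then with high probability it can be clustered with error at most $k^{-A}$, using $d^{O_A(\log k)}$ samples and $d^{O_A(\log k)}\log^{O(1)}(2+\Gamma)$ operations. If $\snr/\sqrt{\log k}\to\infty$ and $n\to\infty$, then $h(g_1)=\exp(-(1+o(1))\snr^2/8)$.
\end{corollary}

\section{Proofs in Section~\ref{sec:cov}}\label{sec:pf1}

We first state two conditions on the noise. Under them, a one-step analysis shows that the algorithm can stop only at an accurate metric. We then show that every other round lowers a potential. Finally we check that the conditions hold with high probability. Throughout, $C$ is large enough that $n^{-1/4}\le e^{-19\kappa L}$ and $n^{-1/8}\le1/2$.

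\paragraph{Conditions for the One-step Analysis.}

\begin{condition}\label{con:poly}
For each $a$ and each polynomial $f$ on $\R^d$ of degree at most $2N$,
\[
\Big|\ave_{j\in I_a}f(\epsilon_j)^2-\E f(\epsilon)^2\Big|\le n^{-1/8}\,\E f(\epsilon)^2,\qquad \epsilon\sim\mathn(0,\Sigma_a).
\]
\end{condition}

\begin{condition}\label{con:half}
For each $a$ and each open or closed halfspace $H$, the fraction of $j\in I_a$ with $\epsilon_j\in H$ is within $n^{-1/4}$ of the probability of $H$ under $\mathn(0,\Sigma_a)$.
\end{condition}

Both conditions are affine invariant, so they apply in every round although $W$ depends on the data. We assume them until Lemma~\ref{lem:whp}. In a given round, write
\[
\mu_a=W\theta_a,\qquad \xi_j=W\epsilon_j,\qquad S=W\Sigma W^T,\qquad S_a=W\Sigma_aW^T .
\]
Then $X_j=\mu_{z_j}+\xi_j$ and $S\preceq S_a\preceq\kappa S$.

\paragraph{Guarantees for One Step.}

\begin{lemma}\label{lem:tail}
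For every $v\ne0$, we have $\sqrt{S(v)}\le\hat s(v)\le7\sqrt{\kappa S(v)}$.
\end{lemma}

\begin{proof}
Let $\sigma=\sqrt{S(v)}$ and $M=\max_a\ip v{\mu_a}$. By Condition~\ref{con:half}, for $x\ge0$ the fraction of all points with $\ip v{X_j}>M+x\sqrt\kappa\sigma$ is at most $e^{-x^2/2}+n^{-1/4}$. This is less than $p_1$ for $x=3\sqrt L$, and less than $p_2$ for $x=7\sqrt{\kappa L}$.

Next consider a cluster attaining $M$. It shows that the fraction of all points with $\ip v{X_j}\ge M+x\sigma$ is at least $2^{-L}(\bar\Phi(x)-n^{-1/4})$. For $x=0$ this is at least $p_1$. For $x=4\sqrt{\kappa L}$ it is at least $2^{-L-1}e^{-16\kappa L}\ge p_2$, because $\bar\Phi(x)\ge e^{-x^2}$ when $x\ge3$. Therefore
\[
M\le q_{p_1}(v)\le M+3\sqrt{\kappa L}\,\sigma,\qquad M+4\sqrt{\kappa L}\,\sigma\le q_{p_2}(v)\le M+7\kappa\sqrt L\,\sigma .
\]
Subtracting gives the claim.
\end{proof}

By Lemma~\ref{lem:tail}, in a round where the algorithm stops,
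\begin{equation}\label{eq:pass}
K_0^{-1}\le S(e)\le K_0\quad\text{for all }e\in\mathcal C.
\end{equation}
The next two lemmas extend \eqref{eq:pass} from the candidates to all directions.

\begin{lemma}\label{lem:upper}
Assume \eqref{eq:pass}. Then $S_a\preceq KI_d$ for each $a$. Moreover, all but a fraction $2^{-L-2}$ of the indices $j\in I_a$ satisfy $\norm{m_j-\mu_a}\le r$.
\end{lemma}

\begin{proof}
Fix $a$.

\emph{The filter keeps the pairs within $I_a$.} Let $\pE$ be found in Step 1, let $0\le s<L$, and let $D=X_j-X_l$. The matrix $B=\pE[\ip vD^{2s}vv^T]$ is positive semidefinite and has an eigenbasis in $\mathcal C$. Hence $\tr(S_aB)\le\kappa\tr(SB)\le\kappa K_0\tr B$, that is,
\[
\pE\big[\ip vD^{2s}S_a(v)\big]\le\kappa K_0\,\pE\ip vD^{2s}.
\]
Average over $(j,l)\in I_a^2$, where $D=\xi_j-\xi_l$, and apply Lemma~\ref{lem:avg} to both sides. For independent $\xi,\xi'\sim\mathn(0,S_a)$ we have $\E\ip v{\xi-\xi'}^{2s}=(2s-1)!!\,(2S_a(v))^s$. We obtain
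\[
\pE S_a(v)^{s+1}\le16\kappa K_0\,\pE S_a(v)^s .
\]
Thus $\pE S_a(v)^L\le(16\kappa K_0)^L$. Applying Lemma~\ref{lem:avg} again,
\[
\ave_{j,l\in I_a}\pE\ip v{X_j-X_l}^{2L}\le4(32\kappa K_0L)^L\le2^{-14L}T_1 .
\]
Lemma~\ref{lem:filter} now gives, for every unit vector $v$,
\begin{equation}\label{eq:kept}
\ave_{j,l\in I_a}(1-\omega_{jl})\le2^{-14L},\qquad \ave_{j,l}\ \omega_{jl}\ip v{X_j-X_l}^{2L}\le2T_1 .
\end{equation}

\emph{Upper bound on $S_a$.} Fix a unit vector $v$, and put $\lambda=S_a(v)$ and $\tau_{jl}=\ip v{\xi_j-\xi_l}^{2L}$. By Lemma~\ref{lem:avg},
\[
\ave_{j,l\in I_a}\tau_{jl}\ge\tfrac14(2L\lambda/3)^L,\qquad \ave_{j,l\in I_a}\tau_{jl}^2\le4(4L\lambda)^{2L}.
\]
The Cauchy--Schwarz inequality and \eqref{eq:kept} yield
\[
\ave_{j,l\in I_a}\omega_{jl}\tau_{jl}\ge\tfrac14(2L\lambda/3)^L-2^{1-7L}(4L\lambda)^L\ge\tfrac18(2L\lambda/3)^L .
\]
Since $|I_a|^2\ge4^{-L}n^2$, the left side is at most $4^L\cdot2T_1$. Therefore $\lambda^L\le16(6K_1)^L$, and $\lambda\le24K_1=K$ because $L\ge2$. This holds for every cluster, so
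\begin{equation}\label{eq:mom}
\ave_{l\in I_b}\ip v{\xi_l}^{2L}\le2(KL)^L\quad\text{for all }b\in[k]\text{ and all unit vectors }v .
\end{equation}

\emph{The centers.} For $j\in I_a$, put
\[
\bar\omega_j=\ave_l\omega_{jl},\qquad A_j=\ave_l\omega_{jl}\norm{\mu_{z_l}-\mu_a}^{2L}.
\]
By \eqref{eq:kept} and Markov's inequality, all but a fraction $2^{1-14L}\le2^{-L-3}$ of $I_a$ satisfy $\ave_{l\in I_a}\omega_{jl}\ge1/2$. For these $j$ we have $\bar\omega_j\ge2^{-L-1}$.

Let $e_b$ be a unit vector with $\ip{e_b}{\mu_b-\mu_a}=\norm{\mu_b-\mu_a}$. For $j\in I_a$ and $l\in I_b$,
\[
\norm{\mu_b-\mu_a}=\ip{e_b}{X_l-X_j}-\ip{e_b}{\xi_l}+\ip{e_b}{\xi_j}.
\]
Raise this to the power $2L$, multiply by $\omega_{jl}$, and sum over $j$, $l$ and $b$. Using \eqref{eq:kept}, \eqref{eq:mom} and $T_1\le(KL)^L$, we get
\[
\ave_{j\in I_a}A_j\le2^L\cdot k\cdot9^L\big(2T_1+4(KL)^L\big)\le6(36KL)^L .
\]
So all but a fraction $2^{-L-3}$ of $I_a$ satisfy $A_j\le48(72KL)^L$.

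Suppose $j$ has both properties. The vector $m_j-\mu_a$ is the $\omega_{jl}$-weighted mean of $(\mu_{z_l}-\mu_a)+\xi_l$. Apply Jensen's inequality to each of the two parts, using \eqref{eq:mom} in the direction of the weighted mean of the $\xi_l$. This gives
\[
\norm{m_j-\mu_a}\le\Big(\frac{A_j}{\bar\omega_j}\Big)^{\frac1{2L}}+\Big(\frac{2(KL)^L}{\bar\omega_j}\Big)^{\frac1{2L}}\le\big(12\cdot96^{1/4}+2\big)\sqrt{KL}\le r .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:thin}
Assume \eqref{eq:pass}. Then $S\succeq\eta I_d$.
\end{lemma}

\begin{proof}
Suppose that $S(u)<\eta$ for a unit vector $u$. Let $a$ maximize $\ip u{\mu_a}$. By Lemma~\ref{lem:upper}, some $m=m_j$ satisfies $\norm{m-\mu_a}\le r$. We examine Step 3 for this $j$. Let $\mathcal V$ be the value of \eqref{eq:obj} that the algorithm finds, and set
\[
x=\frac{N^2}{K_0c^2}=\frac{N}{2^{14}KK_0}\ge128\sqrt{NL}.
\]
Note that $r\le\sqrt{KN}=c/128$.

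\emph{The filter keeps $I_a$.} Apply Lemma~\ref{lem:avg}, and then Lemma~\ref{lem:gauss}(a) with $c'=0$ and $R=\sqrt{KN}$. Every pseudo-expectation satisfies
\[
\ave_{l\in I_a}\pE\ip v{X_l-m}^{2N}\le2(e^2KN)^N\le2^{-8N}T_2 .
\]
By Lemma~\ref{lem:filter},
\begin{equation}\label{eq:kept2}
\ave_{l\in I_a}(1-\omega'_l)\le2^{-8N},\qquad \ave_l\omega'_l\ip u{X_l-m}^{2N}\le2T_2 .
\end{equation}

\emph{Upper bound on $\mathcal V$.} We evaluate the objective at $v=u$. Let $y_l=\ip u{X_l-m}$. The choice of $a$ gives $y_l\le r+\ip u{\xi_l}$ for \emph{every} $l\in[n]$. Distinguishing the two signs of $c+y_l$, we find
\[
(c+y_l)^{2N}\le y_l^{2N}+(c+r+\ip u{\xi_l})^{2N}.
\]
Each $S_b(u)$ is at most $\kappa\eta$. By \eqref{eq:kept2}, Condition~\ref{con:poly} and \eqref{eq:scalar} below,
\begin{equation}\label{eq:Vup}
\mathcal V\le1+2T_2+2(c+r)^{2N}e^{2N^2\kappa\eta/c^2}\le3(c+r)^{2N}e^{x/32}.
\end{equation}
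Here the term $1$ is the optimization error, and we used $c^{2N}=4^NT_2$.

\emph{Lower bound on $\mathcal V$.} Let $\pE$ be the minimizer found, and let $\tau_l=\pE(c+\ip v{X_l-m})^{2N}\ge0$. Then $\tau_l^2\le\pE(c+\ip v{X_l-m})^{4N}$. Lemmas~\ref{lem:avg} and~\ref{lem:gauss} give
\[
\ave_{l\in I_a}\tau_l\ge\tfrac12(c-r)^{2N},\qquad \ave_{l\in I_a}\tau_l^2\le2(c+r)^{4N}e^{N/2048}.
\]
By Cauchy--Schwarz, \eqref{eq:kept2} and $(c+r)/(c-r)\le129/127$,
\[
\ave_{l\in I_a}(1-\omega_l')\tau_l\le2^{-4N}\sqrt2\,(c+r)^{2N}e^{N/4096}\le\tfrac14(c-r)^{2N}\le\tfrac12\ave_{l\in I_a}\tau_l .
\]
Hence $\mathcal V\ge2^{-L-1}\ave_{l\in I_a}\tau_l$.

The matrix $\pE[vv^T]$ is positive semidefinite, has trace one, and has an eigenbasis in $\mathcal C$. So \eqref{eq:pass} implies $\pE S_a(v)\ge\pE S(v)\ge1/K_0$. Let $s$ be the power of two in $(x/8,x/4]$. Then $1\le s\le N/2$, and Lemmas~\ref{lem:avg} and~\ref{lem:gauss}(b) give
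\begin{equation}\label{eq:Vlow}
\mathcal V\ge2^{-L-2}(c-r)^{2N}\Big(\frac{x}{2s}\Big)^s\ge2^{-L-2}(c-r)^{2N}2^{x/8}.
\end{equation}

\emph{Contradiction.} We have $2N\log\frac{c+r}{c-r}\le6Nr/c\le2\sqrt{NL}$. Comparing \eqref{eq:Vup} with \eqref{eq:Vlow},
\[
\frac x{20}\le\Big(\frac{\log2}8-\frac1{32}\Big)x\le(L+2)\log2+\log3+2\sqrt{NL}\le4\sqrt{NL}.
\]
This contradicts $x\ge128\sqrt{NL}$.
\end{proof}

\paragraph{Guarantees for Multiple Iterations.}
We track Stein's loss
\[
\mathcal L(W)=\tr S-\log\det S-d\ge0 .
\]
Up to an additive constant, this is twice the expected negative log-likelihood of $\mathn(0,\Sigma)$ noise under the fitted covariance $(W^TW)^{-1}$.

\begin{lemma}\label{lem:progress}
Initially $\mathcal L(W)\le d(1+\log(2\kappa+2\Gamma^2))$. Each update in Step 4 lowers $\mathcal L(W)$ by at least $0.4$.
\end{lemma}

\begin{proof}
The sample variance of $\ip v{Y_j}$ equals $\min_t\ave_j(\ip v{Y_j}-t)^2$. Apply Condition~\ref{con:poly} to affine functions within each cluster. The average is at least $\Sigma(v)/2$ for every $t$, and at most $2(\kappa+\Gamma^2)\Sigma(v)$ for $t=\ip v{\theta_1}$. So the eigenvalues of the initial $S$ lie in $[(2\kappa+2\Gamma^2)^{-1},2]$, which proves the first claim.

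An update changes $\mathcal L$ by exactly $(\gamma^2-1)S(e)-\log\gamma^2$. If $\gamma^2=1/2$, then $S(e)\ge4$ by Lemma~\ref{lem:tail}, and the change is at most $\log2-2$. If $\gamma^2=2$, then $S(e)\le1/4$, and the change is at most $1/4-\log2$. Both numbers are below $-0.4$.
\end{proof}

\paragraph{Probability of the Conditions and Proof of the Main Theorem.}

\begin{lemma}\label{lem:whp}
If $n\ge(2d)^{CL}$ with $C$ large enough, then Conditions~\ref{con:poly} and~\ref{con:half} both hold with probability at least $1-n^{-1/2}$.
\end{lemma}

\begin{proof}
Fix $a$. Take an orthonormal basis, under $\mathn(0,\Sigma_a)$, of the polynomials of degree at most $2N$. It has at most $(2d)^{2N}$ elements. Gaussian hypercontractivity states that $\E f^4\le9^{\deg f}(\E f^2)^2$ \cite{Janson}. Hence the empirical Gram matrix $\hat G$ of this basis satisfies
\[
\E\norm{\hat G-I}_F^2\le(2d)^{4N}81^N/|I_a| .
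\]
Condition~\ref{con:poly} holds for cluster $a$ whenever $\norm{\hat G-I}_F\le n^{-1/8}$. By Markov's inequality and a union bound over $a$, it fails with probability at most $4^L(6d)^{4N}n^{-3/4}$.

For $m$ i.i.d.\ points in $\R^d$, the Vapnik--Chervonenkis inequality \cite[Theorem 12.5]{DGL} bounds the probability of a deviation above $t$ on some halfspace by $8(m+1)^{d+1}e^{-mt^2/32}$. So Condition~\ref{con:half} fails with probability at most $2^{L+3}(n+1)^{d+1}\exp(-2^{-L-5}\sqrt n)$. Since $N\lesssim L$, each of the two bounds is at most $n^{-1/2}/2$ for large $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
Work on the event of Lemma~\ref{lem:whp}. Lemma~\ref{lem:progress} bounds the number of rounds. In the last round \eqref{eq:pass} holds, so Lemmas~\ref{lem:upper} and~\ref{lem:thin} give the statement about the centers and $\eta I_d\preceq W\Sigma W^T\preceq KI_d$. The latter is equivalent to $\eta\hat\Sigma\preceq\Sigma\preceq K\hat\Sigma$.

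By Lemma~\ref{lem:filter}, a round solves $O(n^2)$ semidefinite programs and tests $O(n^4Ld)$ directions. Each program has size $(2d)^{O(N)}\le n^{O(1)}$. In every round, $\norm S\le2\mathcal L(W)+2$, and Condition~\ref{con:poly} gives $\norm{\Sigma^{-1/2}\epsilon_j}^2\le2\kappa nd$. Thus the vectors $X_j-X_l$ and $X_l-m_j$ have norm at most $(n(2+\Gamma))^{O(1)}$. The logarithms of the objective coefficients are therefore $O(N\log(n(2+\Gamma)))$, and the operation count follows.
\end{proof}

\section{Proofs in Section~\ref{sec:clu}}\label{sec:pf2}

\subsection{Proof of the Lower Bound}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
For (i), take a closest pair of centers. By the Neyman--Pearson lemma, the two error probabilities of any test between these components sum to at least $2\bar\Phi(\snr/2)$.

For (ii), take $\Sigma=I_d$ and let the $\theta_a$ be orthogonal vectors of length $\snr/\sqrt2$. Every pairwise Kullback--Leibler divergence equals $\snr^2/2$. Fano's inequality then gives the stated bound for the average error over the clusters.
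\end{proof}

\subsection{Proof of the Upper Bound}

\begin{proof}[Proof of Theorem~\ref{thm:clu}]
Work on the event of Lemma~\ref{lem:whp}, with the notation of the last round. Since $S\succeq\eta I_d$, for $C$ large enough we have
\[
\norm{\mu_a-\mu_b}\ge\sqrt\eta\,\Delta_{a,b}\ge24r\quad\text{for all }a\ne b .
\]

\emph{Selection of the centers.} Call $j$ good if $\norm{m_j-\mu_{z_j}}\le r$. By Theorem~\ref{thm:cov}, at most $2^{-L-2}n$ indices are not good, and each cluster has at least $2^{-L-1}n$ good ones. So $m_j$ is popular for every good $j$. Also, every popular point is within $2r$ of some good $m_l$, and hence within $3r$ of some $\mu_a$.

Two selected points cannot both be within $3r$ of the same $\mu_a$. By maximality, each $\mu_a$ is within $7r$ of a selected point. That point is within $3r$ of some $\mu_b$, and the separation forces $b=a$. Thus exactly $k$ points are selected, and after relabeling, $\norm{\hat m_a-\mu_a}\le3r$.

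\emph{The rule $g_0$.} Suppose a point with $Wy=\mu_b+\xi$ is assigned to $a\ne b$. Let $e$ be the unit vector along $\hat m_a-\hat m_b$. Then $\ip e{Wy-\hat m_b}\ge\norm{\hat m_a-\hat m_b}/2$, so
\begin{equation}\label{eq:err0}
\ip e\xi\ge\tfrac12\norm{\mu_a-\mu_b}-6r\ge\tfrac14\sqrt\eta\,\Delta_{a,b}.
\end{equation}
Since $S_b\preceq KI_d$, we obtain $h(g_0)\le k\exp(-\eta\,\snr^2/(32K))$. This implies \eqref{eq:g0}, because $k\le2^L$ and $\snr\ge C\sqrt L$.

\emph{The parameter update.} Let $\kappa=1$. Step 2 is affine equivariant given the labels $\hat z$, so we may assume $\Sigma=I_d$. Put
\[
\zeta=\sqrt L/\snr,\qquad \rho=n^{-1/8},\qquad K'=16K/\eta .
\]
By \eqref{eq:err0}, \eqref{eq:mom} and Markov's inequality, the fraction of $I_b$ assigned to $a$ is at most $2(K'L/\Delta_{a,b}^2)^L$. Let $\delta_j=\theta_{z_j}-\theta_{\hat z_j}$ and $\ell=\ave_j\norm{\delta_j}^2$. For $C$ large we have $8K'\zeta^2\le1/2$, and so
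\[
4^L\ell\le4^L\cdot2kK'L(K'\zeta^2)^{L-1}\le16K'L(8K'\zeta^2)^{L-1}\lesssim\zeta^2 .
\]
As $\snr\ge1$, at most $n\ell$ points are mislabeled. In particular, $\hat I_a=\{j:\hat z_j=a\}$ has at least $|I_a|/2$ elements.

Let $v$ be a unit vector. Condition~\ref{con:poly}, applied to $\ip v\cdot$ and $1\pm\ip v\cdot$, gives
\[
\Big|\ave_{j\in I_a}\ip v{\epsilon_j}^2-1\Big|\le\rho,\qquad \Big|\ave_{j\in I_a}\ip v{\epsilon_j}\Big|\le\rho .
\]
Only mislabeled points lie in the symmetric difference of $I_a$ and $\hat I_a$. By Cauchy--Schwarz,
\[
|\ip v{\hat\theta_a-\theta_a}|=\frac{1}{|\hat I_a|}\Big|\sum_{j\in\hat I_a}\ip v{\delta_j+\epsilon_j}\Big|\le\frac{n\sqrt\ell+|I_a|\rho+n\sqrt{2\ell}}{|I_a|/2}\lesssim\zeta+\rho .
\]
Next, $Y_j-\hat\theta_{\hat z_j}=\epsilon_j+\delta_j+(\theta_{\hat z_j}-\hat\theta_{\hat z_j})$. The triangle inequality for the empirical $L^2$ norm gives $|\tilde\Sigma(v)^{1/2}-1|\lesssim\zeta+\rho$. We have shown that
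\[
\max_a\norm{\hat\theta_a-\theta_a}+\norm{\tilde\Sigma-I_d}\lesssim\zeta+\rho .
\]

\emph{The rule $g_1$.} Let $u=\tilde\Sigma^{-1}(\hat\theta_a-\hat\theta_b)$. For $C$ large, the last display gives $\norm{u-(\theta_a-\theta_b)}\lesssim(\zeta+\rho)\Delta_{a,b}$. If $y=\theta_b+\epsilon$ is assigned to $a\ne b$, then $\ip u{y-(\hat\theta_a+\hat\theta_b)/2}\ge0$. Hence
\begin{equation}\label{eq:err1}
\Big\langle\frac u{\norm u},\epsilon\Big\rangle\ge\Big\langle\frac u{\norm u},\frac{\hat\theta_a+\hat\theta_b}2-\theta_b\Big\rangle\ge\big(1-O(\zeta+\rho)\big)\frac{\Delta_{a,b}}2 .
\end{equation}
The Gaussian tail bound and a union bound over $a$ prove \eqref{eq:g1}, since $\log k\le L=\zeta^2\snr^2$.

\emph{The error on the sample.} By \eqref{eq:err0} and \eqref{eq:err1}, for either rule an error in cluster $b$ requires the noise to lie in one of $k-1$ halfspaces. We bounded the sum of their probabilities above. Condition~\ref{con:half} adds at most $kn^{-1/4}\le n^{-1/5}$ to that sum.
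\end{proof}

\section{Technical Lemmas}\label{sec:tech}

\begin{lemma}\label{lem:filter}
Let $T\ge1$ and $t\le2N$. Algorithm~\ref{alg:filter} makes at most $|J|$ updates, and its output satisfies $\ave_{i\in J}\omega_i\ip v{D_i}^{2t}\le2T$ for every unit vector $v$. If $I\subset J$ and every $\pE$ that it finds satisfies $\ave_{i\in I}\pE\ip v{D_i}^{2t}\le G$, then $\ave_{i\in I}(1-\omega_i)\le G/T$.
\end{lemma}

\begin{proof}
The scores $\tau_i$ are nonnegative, so the weights stay in $[0,1]$. Each update sets a positive weight to zero. At termination the true maximum is at most $T+1\le2T$, and evaluation at $v$ is a pseudo-expectation.

An update lowers $\ave_{i\in I}\omega_i$ by at most $G/\tau_{\max}$, and lowers $\ave_{i\in J}\omega_i$ by at least $T/\tau_{\max}$. The decreases of the second average sum to at most one.
\end{proof}

\begin{lemma}\label{lem:avg}
Assume Condition~\ref{con:poly}. Let $\pE$ be any pseudo-expectation, and let $P(x)=\pE\sum_iF_i(v,x)^2$, where each $F_i$ has degree at most $2N$ in $v$ and at most $2N$ in $x$. For independent $\xi,\xi'\sim\mathn(0,S_a)$,
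\begin{gather*}
\tfrac12\E P(\xi)\le\ave_{j\in I_a}P(\xi_j)\le2\E P(\xi),\\
\tfrac14\E P(\xi-\xi')\le\ave_{j,l\in I_a}P(\xi_j-\xi_l)\le4\E P(\xi-\xi').
\end{gather*}
\end{lemma}

\begin{proof}
Write $F_i=\sum_\alpha v^\alpha F_{i,\alpha}(x)$. The matrix $(\pE v^{\alpha+\alpha'})_{\alpha,\alpha'}$ is positive semidefinite. So $P$ is a sum of squares of polynomials in $x$ of degree at most $2N$, and Condition~\ref{con:poly} applies to each square. For the second line, apply the first in $j$ with $l$ fixed, and then in $l$ with $\xi$ fixed.
\end{proof}

For $g\sim\mathn(0,1)$, we have the expansion
\begin{equation}\label{eq:expand}
\E(y+\sigma g)^{2t}=\sum_{s=0}^t\beta_{t,s}\,y^{2t-2s}\sigma^{2s},\qquad \beta_{t,s}=\frac{(2t)!}{(2t-2s)!\,2^ss!}\le\frac{(2t^2)^s}{s!}.
\end{equation}
In particular,
\begin{equation}\label{eq:scalar}
\E(y+\sigma g)^{2t}\le y^{2t}\exp(2t^2\sigma^2/y^2)\quad\text{for }y>0 .
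\end{equation}
Also, $\beta_{t,s}\ge(t^2/(2s))^s$ when $1\le s\le t/2$.

\begin{lemma}\label{lem:gauss}
Let $\xi\sim\mathn(0,V)$ with $V\preceq KI_d$. Let $\norm\delta\le r$, $c'\ge0$ and $t\le2N$. For a pseudo-expectation $\pE$, put $M_t=\pE\,\E_\xi(c'+\ip v{\delta+\xi})^{2t}$.
\begin{enumerate}
\item[(a)] For every $R\ge c'+r$, we have $M_t\le R^{2t}\exp(2t^2K/R^2)$.
\item[(b)] If $c'\ge r$, then $M_t\ge(c'-r)^{2t}$. If moreover $s\le t/2$ is a power of two, then
\[
M_t\ge(c'-r)^{2t-2s}\Big(\frac{t^2\,\pE V(v)}{2s}\Big)^s .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y(v)=c'+\ip v\delta$. By \eqref{eq:expand},
\[
M_t=\sum_{s=0}^t\beta_{t,s}\,\pE\big[y(v)^{2t-2s}V(v)^s\big].
\]
Each product in brackets is a sum of squares, so every term is nonnegative.

Call a quadratic polynomial $q$ \emph{certified} if it is a sum of squares plus a constant multiple of $\norm v^2-1$. In that case $\pE[qp]\ge0$ for every sum of squares $p$ of degree at most $4N-2$. The polynomials $K-V(v)$ and $r^2-\ip v\delta^2$ are certified. So is $r\pm\ip v\delta$, which equals $(\norm{rv\pm\delta}^2+r^2-\norm\delta^2)/(2r)$ up to a constant multiple of $\norm v^2-1$. Consequently,
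\[
R^2-y^2=R^2-(c'+r)^2+2c'(r-\ip v\delta)+(r^2-\ip v\delta^2)
\]
is certified. When $c'\ge r$, so is
\[
y^2-(c'-r)^2=(r+\ip v\delta)^2+2(c'-r)(r+\ip v\delta).
\]

Replacing the factors $y^2$ and $V(v)$ one at a time gives $\pE[y^{2t-2s}V(v)^s]\le R^{2t-2s}K^s$. Summing over $s$ proves (a).

In the same way, $\pE[y^{2t-2s}V(v)^s]\ge(c'-r)^{2t-2s}\,\pE V(v)^s$ when $c'\ge r$. The term $s=0$ gives the first claim of (b). If $s$ is a power of two, repeated use of $\pE p^2\ge(\pE p)^2$ gives $\pE V(v)^s\ge(\pE V(v))^s$. Keeping only this term proves the second claim.
\end{proof}

\end{document}
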